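\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{Which links bound gropes in the $4$-ball?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the links in the $3$-sphere whose components bound disjoint symmetric gropes of a given height in the $4$-ball. They are the links admitting a solution, in the sense of Cochran, Orr and Teichner, which satisfies one additional condition on second homology. In particular, every $(h+\frac12)$-solvable link bounds gropes of height $h+2$, so the grope filtration and the solvable filtration of concordance are interleaved and have the same intersection. It also follows that the grope filtration does not change when the $4$-ball is replaced by an arbitrary homology ball. No hypothesis on fundamental groups is needed.
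\end{abstract}

\maketitle

\section{Introduction}

Many of the basic questions about $4$-manifolds, the topological surgery conjecture among them, can be phrased as asking whether certain links in $S^3$ are slice \cite{FQ}. Disjoint disks in $D^4$ are hard to find, and it is natural to ask instead whether the components of a link bound disjoint copies of some other $4$-manifold $M$. This question, with an additional requirement that each copy be standardly embedded, is the $M$-slice problem of \cite{K}. It grew out of the A-B slice problem \cite{FL}. The first manifolds to consider are the thickenings of {\em gropes}, the $2$-complexes built from surfaces which represent iterated commutators. This paper treats symmetric gropes, with no restriction on the isotopy class of the individual embeddings.

Let $h\in\{0,\frac12,1,\frac32,\ldots\}$, and let ${\mathcal G}_{h+2}$ be the set of links whose components bound disjoint smooth framed gropes of height $h+2$ in $D^4$. Cochran, Orr and Teichner \cite{COT} introduced this filtration together with the filtration ${\mathcal F}_h$ by {\em $(h)$-solvable} links, and showed that ${\mathcal G}_{h+2}\subset{\mathcal F}_h$. The two conditions are of a different nature. An $(h)$-solution consists of slice disks in some $4$-manifold $X$, and of a hyperbolic basis $\{P_i,Q_i\}$ of $H_2(X)$ carried by surfaces whose fundamental groups lie deep in the derived series of the group $\pi$ of the disk complement. It is a stable notion, and the rank of $H_2(X)$ is unrestricted. The grope condition concerns the $4$-ball itself.

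We call an $(h)$-solution {\em special} if the classes $[Q_i]$ vanish in $H_2(\pi/\pi^{(\lfloor h\rfloor+1)})$. Precise definitions are given in section \ref{definitions section}. The main result is that this one condition accounts for the entire difference between the two filtrations.

\begin{thm}\label{main theorem} \sl For a link $L\subset S^3$ and any $h$, the following are equivalent.
\begin{enumerate}
\item[(a)] $L$ bounds disjoint smooth framed gropes of height $h+2$ in $D^4$.
\item[(b)] $L$ bounds such gropes in some homology $4$-ball.
\item[(c)] $L$ has a special $(h)$-solution.
\end{enumerate}
\end{thm}

The additional condition holds automatically half a step further down the solvable filtration. This gives a converse to the theorem of Cochran, Orr and Teichner.

\begin{thm}\label{interleaving theorem} \sl For knots and links, and for every $h$,
$${\mathcal F}_{h+\frac12}\ \subset\ {\mathcal G}_{h+2}\ \subset\ {\mathcal F}_h .$$
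In particular, a link is $(h)$-solvable for all $h$ if and only if it bounds gropes of every height in $D^4$.
\end{thm}

Some shift is unavoidable: Otto \cite{O} used Milnor's invariants to find, for each integer $n$, an $(n)$-solvable link which is not in ${\mathcal G}_{n+2}$. Knots lying deep in the grope filtration were constructed by Cochran and Teichner \cite{CT} and by Horn \cite{H}, by building the gropes explicitly. I am not aware of an earlier published result deriving gropes of large height in $D^4$ from solvability alone.

The usual way to pass from a stable statement to an unstable one is surgery, which in dimension $4$ requires a good fundamental group. The group $\pi$ of a solution is arbitrary, and according to a recent preprint \cite{OA} no group containing a non-abelian free group is good. Our proof uses Freedman's theorem only in the simply connected case. The surfaces $P_i,Q_i$ are first extended to disjoint gropes which miss the slice disks (section \ref{construction section}). Handles are then added to these gropes until their complement in $X$ is simply connected. At that point they have disjoint embedded caps, which are allowed to cross the slice disks. The capped gropes exhibit $X$ as a connected sum of $D^4$ with copies of $S^2\times S^2$. Removing the summands punctures the slice disks along iterated Bing doubles of the Hopf link, and these punctures are filled in with gropes (section \ref{destabilization section}).

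The moves used in section \ref{construction section} are those of \cite[Chapters 1, 2]{FQ}; they are used in a similar way in \cite[Section 8]{COT} to build Whitney towers inside a solution. Lemma \ref{simply connected lemma} is modeled on Casson's method \cite{C} of killing a perfect fundamental group by finger moves. A related use of perfect groups is due to Davis \cite{D}, who constructs Whitney towers of any height between knots in homology spheres and knots in $S^3$. Consequences and limitations of the theorem are discussed in section \ref{consequences section}.

\section{Gropes and solutions}\label{definitions section}

All manifolds are oriented, and they are smooth unless stated otherwise. The derived series of a group is $\pi^{(0)}=\pi$, $\pi^{(n+1)}=[\pi^{(n)},\pi^{(n)}]$. Throughout the paper we put
$$p=\lceil h\rceil+1,\qquad q=\lfloor h\rfloor+1 ,$$
so that $p=q$ or $p=q+1$.

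\subsection{Gropes.}
A {\em surface} is compact and connected, with at most one boundary circle; genus zero is allowed. It comes with {\em basis curves} $a_1,b_1,\ldots,a_g,b_g$, simple closed curves forming a geometric symplectic basis. We will often use that the complement of the basis curves is connected.

A {\em grope} is obtained from a surface, its {\em bottom stage}, by attaching the boundaries of further surfaces (stages) to some of the basis curves, and repeating this finitely many times. The part attached along a given basis curve is the {\em branch} at that curve, and a basis curve with nothing attached is a {\em tip}. A grope is {\em closed} if its bottom stage is closed.

A circle is regarded as a grope of height $0$. A grope has {\em type} $(r,s)$ if the branches at the curves $a_j$ and $b_j$ of its bottom stage have heights $r$ and $s$ respectively. It has {\em height} $r+1$ if it has type $(r,r)$, and height $r+\frac32$ if it has type $(r+1,r)$. Thus height $h+2$ means type $(p,q)$. For an integer $r$, a loop lies in the $r$-th derived subgroup if and only if it bounds a map of a grope of height $r$.

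An embedded grope in a $4$-manifold is {\em framed} if the normal bundle of each stage $T$ has a trivialization $(e_1,e_2)$ with the following properties.
\begin{itemize}
\item The stages attached to $T$ leave it in the directions $\pm e_1$, with opposite signs on dual curves.
\item If $T'$ is attached along $c\subset T$, and $s$ is the normal to $c$ in $T$, then the trivialization of $T'$ restricts on $c$ to $(s,e_2)$, up to homotopy.
\end{itemize}
A framed grope with boundary has the standard neighborhood $N\times[-1,1]$, where $N$ is its regular neighborhood in ${\mathbb R}^3$ \cite[2.1]{FQ}. A grope embedded in a $3$-manifold $O$ is framed in $O\times{\mathbb R}$. A {\em cap} is a disk attached to a tip according to the same rules. In this paper caps are always embedded, and disjoint from each other and from the stages.

\begin{lemma}\label{parity lemma} \sl
Let $t$ be a tip on a stage $T$ of a framed grope in a spin $4$-manifold. The trivialization of $T$ can be changed, away from $\partial T$ and from the other basis curves, so that every map of a surface with boundary $t$ is homotopic, relative to $t$, to a generic immersion which satisfies the two conditions above along $t$.
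\end{lemma}

{\em Proof.} The framing $(s,e_1,e_2)$ determines a spin structure on the circle $t$. Rotating $(e_1,e_2)$ through a full turn across a parallel copy of the dual curve changes this spin structure, so we may assume it is the bounding one. Then any immersed surface leaving $t$ in the direction $\pm e_1$ has even normal Euler number relative to $(s,e_2)$. Local self-intersections change this number by $\pm2$, so it can be made zero. \qed

\begin{lemma}\label{surgery lemma} \sl
Suppose a stage $T$ of a framed grope has dual curves $a,b$, where $a$ is a tip and the branch $\Gamma$ at $b$ has integer height $r\geq1$. Within a neighborhood of $T\cup\Gamma$ one can replace this handle of $T$ by handles all of whose branches have height $r-1$. The result is again a framed grope.
\end{lemma}

{\em Proof.} Write the neighborhood of $\Gamma$ as $N\times[-1,1]$. After rotating the plane $(s,e_2)$ we may assume that along $b$ the last coordinate is the direction $s$. Remove the annulus $b\times[-1,1]$ from $T$ and attach the two disjoint gropes $\Gamma\times\{\pm1\}$. The normal field $e_2$ of $T$ continues as the normal field of the bottom stage of $\Gamma$ in $N$, so the trivializations fit together. \qed

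\subsection{Bing doubles.}
To a grope $G$ with boundary we associate a link $\beta(G)$ in a solid torus $V$, with one component for each tip. If $G$ is a circle, $\beta(G)$ is the core of $V$. Otherwise take untwisted parallel solid tori $V_1,\ldots,V_g\subset V$, one for each pair $a_j,b_j$ on the bottom stage. In $V_j$ let $U_j,U_j'$ be neighborhoods of the two components of the untwisted Bing double of the core. Place in $U_j$ and $U'_j$ the links associated to the branches at $a_j$ and $b_j$.

The cores of $U_j$, $U_j'$ and $S^3\sm V_j$ form the Borromean rings when $V_j$ is standardly embedded. Each component of the Borromean rings bounds an embedded genus one surface in $S^3$ with two caps, such that the surface misses the other two components and each cap meets one of them in one point. We call it the {\em Borromean capped surface}. The following facts are standard; see \cite{FL} and \cite[Chapter 2]{FQ}.

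\begin{lemma}\label{Bing lemma} \sl \
\begin{enumerate}
\item If all tips of $G$ are capped, the neighborhood of the capped grope is a $2$-handle with attaching circle $\partial G$. The boundaries of the cocores of the caps form the link $\beta(G)$ in the belt region, and their product framings are the untwisted ones.
\item A meridian of $V$ bounds a copy of $G$ embedded in $V\sm\beta(G)$.
\item An untwisted unlink stays an unlink when components are replaced by untwisted parallel copies, or by links $\beta(G)$.
\end{enumerate}
\end{lemma}

{\em Proof.} (1) The Kirby diagram of a thickened surface has a pair of dotted circles for each handle, forming the Borromean rings with the attaching circle. Caps are attached along zero-framed meridians of the dotted circles. They cancel the $1$-handles, and their belt circles take the place of the dotted circles. This is the case of one stage. The general case follows by replacing caps with capped gropes.

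(2) A meridian disk of $V$ meets each $V_j$ in a meridian disk. Replace the latter by a Borromean capped surface. Its caps meet $U_j$ and $U'_j$ in single meridian disks, and we continue inductively.

(3) The untwisted Bing double of an unlink is an unlink. \qed

\subsection{Solutions.}
We use the formulation of solvability by embedded surfaces, as in \cite{CHL, O}.

\begin{defi}\label{solution definition}
An {\em $(h)$-solution} for $L$ consists of the following data.
\begin{itemize}
\item A compact $4$-manifold $X$ with $\partial X=S^3$ and $H_1(X)=0$.
\item A union $\Delta\subset X$ of disjoint embedded disks bounded by $L$. Its exterior is denoted $W$, and $\pi=\pi_1(W)$.
\item Closed embedded surfaces $P_1,Q_1,\ldots,P_k,Q_k\subset W$ with trivial normal bundles, representing a basis of $H_2(X)$. They are disjoint, except that $P_i$ meets $Q_i$ transversely in one point.
\end{itemize}
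It is required that $\pi_1(P_i)$ map into $\pi^{(p-1)}$ and $\pi_1(Q_i)$ map into $\pi^{(q-1)}$. The solution is {\em special} if each $[Q_i]$ lies in the kernel of $H_2(W)\to H_2(\pi/\pi^{(q)})$. A link is {\em $(h)$-solvable} if it has an $(h)$-solution.
\end{defi}

The definition is usually stated in terms of $W$, whose boundary is the zero-framed surgery on $L$. One recovers $X$ and $\Delta$ by attaching $2$-handles to $W$ along the meridians and taking their cocores. Note that $X$ is spin, since $H_1(X)=0$ and its intersection form is even.

\section{Gropes give a special solution}\label{necessity section}

The implication (a)$\Rightarrow$(b) in theorem \ref{main theorem} is trivial. Here we prove (b)$\Rightarrow$(c), following the construction in \cite[Theorem 8.11]{COT} and keeping track of the additional condition.

Suppose $L$ bounds disjoint framed gropes of type $(p,q)$ in a homology ball. Let $\Sigma$ be the union of the bottom stages, let $a_j,b_j$ $(1\leq j\leq k)$ be all of its basis curves, and let $A_j,B_j$ be the stages attached to them. The framing $(s,e_1,e_2)$ identifies a thin neighborhood of $a_j$ with $S^1\times D^3$. It meets $\Sigma$ in $S^1\times(\text{a diameter})$ and $A_j$ in $S^1\times(\text{a radius})$. Replace each of these neighborhoods by $D^2\times S^2$, and call the result $X$. Then $H_1(X)=0$ and $H_2(X)\cong{\mathbb Z}^{2k}$.

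Disks of the form $D^2\times\{\text{point}\}$ turn $\Sigma$ into a union of disks $\Delta$. They also turn $A_j$ into a closed surface $P_j$, disjoint from $\Delta$. Its normal bundle is trivial because the gropes are framed. Its basis curves bound gropes of height $p-1$ in $W$.

Let $T_j$ be the normal circle bundle of $\Sigma$ over a parallel copy of $b_j$, with radius larger than that of the surgery neighborhoods. The tori $T_j$ are disjoint and lie in $W$. The torus $T_j$ meets $\bigcup P_i$ in one point, which is on $P_j$. A longitude of $T_j$ bounds a parallel copy of $B_j$ with a collar removed, so it lies in $\pi^{(q)}$. The image of $\pi_1(T_j)$ in $\pi/\pi^{(q)}$ is therefore cyclic, and $[T_j]$ vanishes in $H_2(\pi/\pi^{(q)})$.

Cut $T_j$ along this longitude and attach two parallel copies of the surface it bounds. The resulting embedded surface $Q_j$ is homologous to $T_j$ in $W$, and has the same intersections with the $P_i$. Its basis curves are parallel to those of $B_j$, so they lie in $\pi^{(q-1)}$. The classes of $P_j,Q_j$ span a unimodular sublattice of rank $2k$, hence form a basis of $H_2(X)$. This is a special $(h)$-solution. \qed

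\section{Construction of a system of gropes}\label{construction section}

We now begin the proof of (c)$\Rightarrow$(a). A {\em system} in $X\sm\Delta$ is a union $K$ of framed closed gropes $G_1,G_1',\ldots,G_k,G_k'$ whose bottom stages represent a basis of $H_2(X)$. The gropes are disjoint, except that the bottom stages of $G_i$ and $G_i'$ meet transversely in one point. Intersection points are always taken off the basis curves.

\begin{proposition}\label{system proposition} \sl
If $L$ has a special $(h)$-solution, then $L$ bounds disjoint disks $\Delta$ in a simply connected $X$, with a system in $X\sm\Delta$ in which each $G_i$ has height $p$ and each $G_i'$ has type $(0,q)$.
\end{proposition}

\subsection{Making $X$ simply connected.}
The group $\pi_1(X)$ is perfect and is a quotient of $\pi$, so it is also the image of $\pi^{(p)}$. Choose finitely many elements of $\pi^{(p)}$ whose images generate $\pi_1(X)$. Each is the boundary of a map to $W$ of a surface $S$ whose basis curves lie in $\pi^{(p-1)}$. A surface with boundary is a thickened graph. So we may take these surfaces to be embedded, and disjoint from each other and from all $P_i,Q_i$.

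Perform surgery on each circle $\partial S$, with the framing given by the inward normal of $S$ and a trivialization of the normal bundle of $S$. Then $S$ closes up to a surface with trivial normal bundle, meeting the belt sphere once. Take these two surfaces as a new pair $P,Q$. The group $\pi$ has been replaced by a quotient, so all conditions in definition \ref{solution definition} still hold, and the solution is still special. From now on $X$ is simply connected.

\subsection{Adding a layer of stages.}
Two standard moves are needed \cite[1.9, 2.5]{FQ}. If a surface $S$ meets a stage $T$ which is attached to a lower stage, a finger move along an arc in $T$ to $\partial T$ replaces the intersection point by two intersections with the lower stage. This is {\em pushing down}. If $S$ meets a surface $R$, and a closed surface $D$ meets $R$ in a single point, the intersection of $S$ with $R$ is removed by joining $S$ to a parallel copy of $D$ with a tube which follows an arc in $R$. This is {\em tubing into $D$}. In both moves the arcs are chosen disjoint from each other, from the other intersection points, and from the basis curves of the surface containing them. The moves then create no intersections with the stages attached to that surface.

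\begin{lemma}\label{layer lemma} \sl
Let $G$ and $H$ each be a disjoint union of $k$ framed closed gropes in $W$, with bottom stages $R_i$ and $R_i^*$ respectively. Suppose that $G\cap H$ consists of one transverse point of $R_i\cap R_i^*$ for each $i$. Let $D_i\subset W$ be closed embedded surfaces with trivial normal bundles, such that $D_i$ meets $H$ in a single transverse point, lying on $R_i^*$. The $D_i$ may meet $G$ and each other.

Suppose some tips of $G$ bound maps of surfaces $S_j\to W$. Then new stages $S_j'$ can be attached to these tips so that $G$ remains a disjoint union of embedded framed gropes and $G\cap H$ is unchanged. Each basis curve of $S_j'$ is freely homotopic in $W$ to a basis curve of $S_j$, of some $D_i$, or of some $R_i^*$.
\end{lemma}

{\em Proof.} By lemma \ref{parity lemma} we may assume that $S=\bigcup S_j$ is generically immersed and is correctly framed along its boundary.

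Push all intersections of $S$ with $H$ down to the surfaces $R_i^*$, and remove them by tubing into the $D_i$. Now $S$ is disjoint from $H$.

Next push each double point of $S$ down to $G$, along an arc in one of its two sheets. Then push all intersections of the interior of $S$ with $G$ down to the surfaces $R_i$. These finger moves stay away from $H$. Now $S$ is embedded, misses $H$, and its interior meets $G$ only in the $R_i$.

Finally remove these points by tubing into parallel copies of the $R_i^*$, displaced in the direction $e_2$. Such copies are disjoint from each other. They miss $H$, whose higher stages leave in the directions $\pm e_1$. If they are close enough to $R_i^*$ they miss $S$, and each meets $G$ in one point. Using thin tubes, we obtain disjoint embedded surfaces $S_j'$ which miss $H$ and meet $G$ only along their boundaries.

Up to homotopy, $S'_j$ is a connected sum of $S_j$ with copies of the $D_i$ and $R_i^*$. This gives the statement about basis curves. Finger moves, and sums with surfaces having trivial normal bundle, do not change the relative Euler number. So the enlarged gropes are framed. \qed

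\subsection{Proof of proposition \ref{system proposition}.}
The basis curves of all $P_i$ and $Q_i$ lie in $\pi^{(q-1)}$. Consequently lemma \ref{layer lemma}, applied with copies of $P_i$ and $Q_i$ in the roles of $D_i$ and $R_i^*$, has the following effect:
\begin{equation}\label{step}
\parbox{0.82\textwidth}{if $1\leq d\leq q$, then to tips lying in $\pi^{(d)}$ one can attach new stages all of whose basis curves lie in $\pi^{(d-1)}$.}
\end{equation}

{\em The gropes $G_i$.} Start with $G=\bigcup P_i$, and take $H=\bigcup Q_i$ and $D_i=P_i$. The basis curves of $P_i$ lie in $\pi^{(p-1)}$, and $p-1\leq q$. Applying (\ref{step}) for $d=p-1,\ldots,1$ extends the $P_i$ to disjoint framed gropes $G_i$ of height $p$. Each $Q_i$ still meets their union in a single point, on $P_i$.

{\em New dual surfaces.} This is where we use that the solution is special. Write $\pi=F/R$ with $F$ free, and let $N\subset F$ be the preimage of $\pi^{(q)}$. By Hopf's formula, the kernel of $H_2(\pi)\to H_2(\pi/\pi^{(q)})$ is $(R\cap[F,N])/[F,R]$. An element of $R\cap[F,N]$ is a product $\prod[f_j,n_j]$, with $n_j\in N$, which is trivial in $\pi$. It defines a map of a closed surface to $W$ sending each $b_j$ into $\pi^{(q)}$. The kernel of $H_2(W)\to H_2(\pi)$ consists of spherical classes. So, after a connected sum with a sphere, we obtain a map of a closed surface $Q_i'\to W$ which is homologous to $Q_i$ and has all $b_j$ in $\pi^{(q)}$.

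Make the $Q_i'$ generically immersed, with double points adding up to zero. Push their intersections with the $G_j$ down to the $P_j$. Since $Q_i'\cdot Q_j'=0$ and $Q_i'\cdot P_j=Q_i\cdot P_j$, all intersection points come in pairs of opposite sign, apart from one point of each $Q_i'\cap P_i$. Remove each pair by adding to $Q_i'$ a tube which follows an arc in the other sheet. Arcs in $P_j$ are chosen off its basis curves. Each tube is a new handle of $Q_i'$, and we take its small meridional circle, which is null-homotopic in $W$, as the new curve $b$.

The $Q_i'$ are now disjoint and embedded, and their normal bundles are trivial because $[Q_i]^2=0$. Each meets $\bigcup G_j$ in one point, on $P_i$, and all of its curves $b_j$ lie in $\pi^{(q)}$.

{\em The gropes $G_i'$.} Now start with $G=\bigcup Q_i'$, and take $H=\bigcup G_i$ and $D_i=Q_i$, the original dual surfaces. Apply (\ref{step}) with $d=q$ to the curves $b_j$ of the $Q_i'$, and then with $d=q-1,\ldots,1$ to all basis curves of the successive new stages. This gives the gropes $G'_i$ of type $(0,q)$. \qed

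\section{Returning to the $4$-ball}\label{destabilization section}

\subsection{A simply connected complement.}
An {\em auxiliary handle of height $d$} on a stage is a pair of basis curves $a,b$ such that $a$ is a tip and the branch at $b$ has height $d$.

\begin{lemma}\label{simply connected lemma} \sl
Let $X$ be simply connected and let $K\subset X\sm\Delta$ be a system. By adding auxiliary handles to the bottom stages, of any prescribed integer height $d\geq1$ on each of them, one obtains a system $K^+\subset X\sm\Delta$ with $\pi_1(X\sm K^+)=1$.
\end{lemma}

{\em Proof.} Put $\Pi=\pi_1(X\sm K)$. We begin with two properties of this group.

First, $\Pi$ is perfect. Indeed, $H_1(K)$ is free on the tips and $H_2(K)$ is free on the bottom stages. So the map $H_2(X)\to H_2(X,X\sm K)\cong H^2(K)$ is given by the intersection form, and it is onto. Hence $H_1(X\sm K)=0$.

Second, $\Pi$ is normally generated by the meridians of the bottom stages. Since $X$ is simply connected, it is normally generated by the meridians of all stages. Suppose a stage $T'$ is attached along $c\subset T$. The normal circle bundle of $T$ over a parallel copy of the curve dual to $c$ is a torus which meets $K$ in one point, on $T'$. So the meridian of $T'$ is a commutator of a meridian of $T$ with another element, and the claim follows by induction.

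It therefore suffices to add handles so that $\Pi$ is replaced by a quotient in which the meridians of the bottom stages are central. Such a quotient is abelian and perfect, hence trivial.

{\em The construction.} Fix a bottom stage $R$. Choose a small ball meeting $K$ in a standard disk in $R$. Attach to it thin $1$-handles, disjoint from $K$ and $\Delta$, whose cores generate $\Pi$. The result is a handlebody $B\cong\natural^r S^1\times D^3$. We take the handlebodies for different bottom stages to be disjoint. In $O=\partial B$ the circle $C=O\cap K$ bounds a disk $E$ lying in the boundary of the small ball.

The free group $\pi_1(O\sm E)$ maps onto $\Pi$. Since $\Pi$ is perfect, there are elements $w_1,\ldots,w_l$ of the $d$-th derived subgroup of this free group whose images generate $\Pi$. A grope with boundary embeds in ${\mathbb R}^3$ with a handlebody as its neighborhood. Hence there are disjoint embedded gropes $\Gamma_1,\ldots,\Gamma_l\subset O\sm E$ of height $d$ whose boundaries are freely homotopic to the $w_t$.

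Let $T_t$ be the boundary of a thin tubular neighborhood of $\partial\Gamma_t$ in $O$, and shrink $\Gamma_t$ so that it is attached along a longitude of $T_t$. Join each $T_t$ to a fixed side of $E$ by a tube. Choose its path so that the longitude, based along the tube, represents $w_t$. We obtain a grope $E^+\subset O$ with boundary $C$, whose bottom stage is a disk with $l$ auxiliary handles of height $d$.

Let $O\times[0,1]$ be a collar in $B$, with $O\times\{0\}=\partial B$. Replace the disk $K\cap B$ by
$$E'=\big(C\times[0,\tfrac12]\big)\cup\big(E^+\times\{\tfrac12\}\big),$$
with corners rounded. Doing this for every bottom stage gives a system $K^+$ disjoint from $\Delta$.

{\em The fundamental group.} The exterior of $E'$ in $B$ is the union of three pieces: the exterior of $C$ in $O$ times $[0,\frac13]$, the exterior of $E^+$ in $O$ times $[\frac13,\frac23]$, and a smaller copy of $B$. The grope $E^+$ collapses to a graph. So its exterior in $O$ is connected, and the fundamental group of this exterior maps onto $\pi_1(O)=\pi_1(B)$. By van Kampen's theorem, $\pi_1(O\sm C)\to\pi_1(B\sm E')$ is onto. For the original disk $K\cap B$ the corresponding map is an isomorphism. Another application of van Kampen's theorem shows that $\pi_1(X\sm K^+)$ is a quotient of $\Pi$.

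Finally consider the normal circle bundle of the new bottom stage over a parallel copy of $\partial\Gamma_t$. The curve dual to $\partial\Gamma_t$ is a tip, so this torus is disjoint from $K^+$. One of its generators is the meridian $m$ of $R$. The other, pushed in the collar direction to $O\sm C$, is $w_t$. Thus $[m,w_t]=1$ for all $t$, and $m$ is central. \qed

\medskip

Apply the lemma to the system of proposition \ref{system proposition}, using auxiliary handles of height $p$ on the $G_i$ and of height $q$ on the $G_i'$. We keep the notation $K$, $G_i$, $G_i'$ for the result. The grope $G_i'$ still has type $(0,q)$. The grope $G_i$ has height $p$ apart from its auxiliary handles.

\subsection{Caps.}
We use the simply connected disk embedding theorem in the following form \cite{F}, \cite[5.1A]{FQ}, \cite{DET}.

\medskip

{\sl Let $Y$ be a simply connected $4$-manifold, and let $f_1,\ldots,f_r$ be immersed disks in $Y$ with disjoint embedded boundaries in $\partial Y$. Suppose there are framed immersed spheres $g_1,\ldots,g_r$ with zero self-intersection numbers such that $f_i\cdot g_j=\delta_{ij}$ and $g_i\cdot g_j=0$. Then there are disjoint, locally flat, topologically embedded disks in $Y$ with the same framed boundaries as the $f_i$.}

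\medskip

Let $\mathcal N$ be a regular neighborhood of $K$, disjoint from $\Delta$, and let $Y=X\sm\operatorname{int}\mathcal N$. Then $Y$ is simply connected and spin. Normalize the trivializations along all tips as in lemma \ref{parity lemma}. Pushing the tips in the directions $\pm e_1$ gives disjoint framed circles $t_1,\ldots,t_r\subset\partial\mathcal N$. They bound immersed disks $f_i\subset Y$ with the required framings.

The $t_i$ form a basis of $H_1(\mathcal N)$. Restrict the dual basis of $H^1(\mathcal N)$ to $\partial\mathcal N$, and take Poincar\'e duals. With suitable signs, this gives classes $u_j\in H_2(\partial\mathcal N)$ satisfying $f_i\cdot u_j=\delta_{ij}$ in $Y$. Also $u_i\cdot u_j=0$ in $Y$, since these classes come from the boundary. Represent $u_j$ by an immersed sphere $g_j\subset Y$ whose double points add up to zero. Its normal bundle is trivial because $u_j\cdot u_j=0$.

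The theorem now provides topologically embedded caps, with product neighborhoods, for all tips of $K$. By topological transversality \cite[9.5]{FQ} we may assume that $\Delta$ meets these neighborhoods in finitely many cocore disks.

Let ${\mathcal N}_i$ be the neighborhood of $G_i\cup G_i'$ together with its caps. Write $\dot G_i$ and $\dot G_i'$ for the gropes with boundary obtained by removing small disks around the point $G_i\cap G'_i$. By lemma \ref{Bing lemma}(1), ${\mathcal N}_i$ is a $4$-ball with two $2$-handles attached along the zero-framed Hopf link. So it is a punctured $S^2\times S^2$, and its boundary is a $3$-sphere. The two belt regions are neighborhoods $V'$ and $V$ of the components of a zero-framed Hopf link in this sphere, and they contain $\beta(\dot G_i)$ and $\beta(\dot G'_i)$ respectively. The link
$$J_i=\Delta\cap\partial{\mathcal N}_i$$
consists of some number, possibly zero, of untwisted parallel copies of each component of $\beta(\dot G_i)\cup\beta(\dot G_i')$.

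Replace each ${\mathcal N}_i$ by a $4$-ball $\mathcal B_i$. The resulting topological manifold is simply connected, has no second homology, and has boundary $S^3$. By Freedman's theorem \cite{F} it is homeomorphic to $D^4$, by a homeomorphism which may be taken to be the identity on a boundary collar. In this $4$-ball, what remains of $\Delta$ is a union $\Delta^\circ$ of disjoint planar surfaces with boundary $L\cup J_1\cup\dots\cup J_k$.

\subsection{Filling in the punctures.}
Fix $i$. Let $a_j,b_j$ be the basis curves of the bottom stage of $G_i'$, and let $\Gamma_j$ be the branch at $b_j$, a grope of height $q$. Since $a_j$ is a tip, the link $\beta(\dot G_i')\subset V$ consists of the cores of the solid tori $U_j$ and of the links $\beta(\Gamma_j)\subset U_j'$.

\begin{lemma}\label{filling lemma} \sl
The link $J_i$ bounds disjoint smooth framed gropes in $\mathcal B_i$, as follows. A component parallel to the core of $U_j$ bounds a grope with bottom stage of genus one, whose two branches are copies of $\dot G_i$ and $\Gamma_j$. Every other component bounds a disk.
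\end{lemma}

{\em Proof.} Let $c$ be a component parallel to the core of $U_j$. Consider its Borromean capped surface with respect to $U_j'$ and $S^3\sm V_j$. It may be chosen to miss the other parallel copies of $c$. One cap meets $U_j'$ in a meridian disk. The other leaves $V_j$ in a disk bounded by a longitude of $V_j$. As the solid tori $V_1,V_2,\ldots$ are untwisted parallels in $V$, that disk can be chosen to miss the other $V_l$ and to meet $V'$ in a single meridian disk.

By lemma \ref{Bing lemma}(2), these two meridian disks can be replaced by copies of $\Gamma_j$ in $U_j'$ and of $\dot G_i$ in $V'$ which miss $J_i$. So $c$ bounds a grope of the required form in $S^3$, disjoint from the other components of $J_i$.

Move inward through a collar $S^3\times[0,1]$ of $\partial\mathcal B_i$, extending $J_i$ as a product. End each such component $c$ with its grope, using a different level $S^3\times\{t\}$ for each $c$. These gropes are disjoint and framed. The components which remain lie in $V'$ and in the $U_j'$. The cores of these solid tori form an untwisted unlink, so by lemma \ref{Bing lemma}(3) the remaining components form an unlink. They bound disjoint disks in the rest of $\mathcal B_i$. \qed

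\subsection{Completion of the proof of theorem \ref{main theorem}.}\label{completion}
Attach the gropes of lemma \ref{filling lemma} to $\Delta^\circ$. This gives disjoint framed gropes bounded by $L$. On each dual pair of curves of a bottom stage, one branch is some $\Gamma_j$ and has height $q$. The other is a copy of some $\dot G_i$, which has height $p$ apart from auxiliary handles of height $p$ on its lowest stage. Apply lemma \ref{surgery lemma} to each of these auxiliary handles. It is replaced by handles whose branches have height $p-1$, so the branch now has height $p$. Thus $L$ bounds disjoint framed gropes of type $(p,q)$, that is, of height $h+2$.

These gropes are smooth in the abstract smooth manifold
\begin{equation}\label{Z}
Z=(\Delta^\circ\times D^2)\cup\mathcal B_1\cup\dots\cup\mathcal B_k ,
\end{equation}
but so far $Z$ is only topologically embedded in $D^4$. The appendix converts them into smooth gropes in the standard $4$-ball, which completes the proof. \qed

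\section{The grope filtration}\label{consequences section}

\subsection{Proof of theorem \ref{interleaving theorem}.}
The inclusion ${\mathcal G}_{h+2}\subset{\mathcal F}_h$ is contained in section \ref{necessity section}. For the other inclusion, note that a surface whose fundamental group maps into $\pi^{(q)}$ is trivial in $H_2(\pi/\pi^{(q)})$.

Suppose $L$ has an $(h+\frac12)$-solution. If $h$ is an integer, then $p=q$. One surface of each pair has fundamental group in $\pi^{(q)}$ and the other in $\pi^{(q-1)}$. Calling the first one $Q_i$ gives a special $(h)$-solution. If $h$ is not an integer, then $p=q+1$, and both surfaces of each pair have fundamental group in $\pi^{(q)}$. This is again a special $(h)$-solution. In both cases $L\in{\mathcal G}_{h+2}$ by theorem \ref{main theorem}. \qed

\subsection{Further consequences.}
A disk is a grope of every height, so the implication (b)$\Rightarrow$(a) gives the following.

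\begin{cor} \sl
A link which is slice in a homology $4$-ball bounds disjoint smooth framed gropes of every height in $D^4$.
\end{cor}

Schneiderman \cite[Corollary 2]{S} proved that a knot bounding a grope in $D^4$ bounds a Whitney tower of the same height, and suggested that the grope condition is probably the stronger one. A knot bounding a Whitney tower of height $h+2$ is $(h)$-solvable \cite[Theorem 8.12]{COT}. So theorem \ref{interleaving theorem} limits the difference to half a step.

\begin{cor} \sl
Let $h\geq\frac12$. A knot which bounds a Whitney tower of height $h+2$ in $D^4$ bounds a grope of height $h+\frac32$.
\end{cor}

Results about solvability now transfer directly to gropes. For instance, for integers $n\geq1$ we have ${\mathcal F}_n\subset{\mathcal G}_{n+\frac32}$ and ${\mathcal G}_{n+\frac52}\subset{\mathcal F}_{n+\frac12}$. So for knots, the group ${\mathcal F}_n/{\mathcal F}_{n+\frac12}$ is a subquotient of ${\mathcal G}_{n+\frac32}/{\mathcal G}_{n+\frac52}$.

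\subsection{Summary.}
At each finite height, the existence of gropes in $D^4$ is equivalent to a stable condition, whatever the fundamental group of the solution. The argument stops short of disks. The caps in section \ref{destabilization section} cross $\Delta$, and there is no control over the number of crossings as $h$ grows. In particular it does not decide whether a knot in $\bigcap{\mathcal F}_h=\bigcap{\mathcal G}_h$ is topologically slice. It also gives no control over the isotopy classes of the individual gropes, which is what the A-B slice problem requires. None of the proofs depends on \cite{OA}.

\section{Appendix: smoothing.}

Two known results are needed.

\begin{enumerate}
\item[(i)] {\sl A topological embedding of an open $0$- or $1$-handle in a smooth $4$-manifold, smooth near its attaching region, is isotopic relative to that region to one which is smooth near the core. A topologically embedded open $2$-handle, smooth near its attaching region, contains a smooth Casson handle with the same attaching circle.} This is Quinn's theorem \cite[2.2.2, 2.2.4]{Q}; see \cite[Section 5]{G} for an exposition.
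\item[(ii)] {\sl The attaching circle of a Casson tower of height $d$ bounds a smooth framed grope of height $d$ inside the tower.} This is due to Ray \cite{R}; see also \cite{CP}.
\end{enumerate}

Consider the manifold $Z$ in (\ref{Z}). Its embedding in $D^4$ is smooth on a collar of $L\times D^2$. Choose a small disk in the interior of each planar surface of $\Delta^\circ$, away from that collar and from the basis curves of our gropes. Then $Z$ is built from the collar and the $0$-handles $\mathcal B_i$ by attaching $1$-handles, followed by one $2$-handle for each component of $L$, whose core is the chosen disk. The gropes of section \ref{completion} may be assumed to meet these $2$-handles only in their cores.

By (i), after an isotopy and after shrinking the handles, the embedding of $Z$ is smooth on the $0$- and $1$-handles. The gropes are then smooth except along the cores of the $2$-handles. Each $2$-handle contains a smooth Casson handle, and hence by (ii) a smooth framed grope of height $p+1$ with the same boundary as the core. Replace the cores by these gropes.

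This adds handles to the bottom stages, with branches of height $p$ on both curves of each new pair. The normal bundle of a surface with boundary has a trivialization with any prescribed behavior along its basis curves, so the enlarged gropes are framed. If $q<p$, discard the top stages of one branch in each new pair. The result is a disjoint union of smooth framed gropes of type $(p,q)$ in $D^4$, bounded by $L$. \qed

\end{document}
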